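\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\Hs}{\mathcal H^s}
\newcommand{\sd}{\mathsf d}
\newcommand{\sr}{\mathsf r}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Sobolev threshold for 2D elastic waves]{Sharp $H^s(\R^2)$ ill-posedness and well-posedness for the 2D elastic wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Sobolev threshold for the 2D elastic wave system is $s_*=1+\frac{\sqrt{13}}2\approx2.803$. The Cauchy problem is locally well-posed in $H^s(\R^2)$ for $s>s_*$, while for $2<s<s_*$ there are arbitrarily small $H^s$ data with no $H^s$ solution. Ill-posedness was known in $H^{11/4}$, which is the Smith--Tataru exponent for a single quasilinear wave equation. The larger threshold is caused by the presence of two wave speeds: a shear wave can trap a pressure pulse and keep it from dispersing while it steepens. The matching Strichartz estimate is proved by interaction Morawetz inequalities, without a parametrix.
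\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study how much Sobolev regularity is needed to solve the equations of nonlinear elasticity in the plane. The displacement $U=(U_1,U_2)$ of a homogeneous, isotropic, hyperelastic body obeys
\begin{equation}\label{elas}
\partial_t^2U-c_2^2\Delta U-(c_1^2-c_2^2)\nabla(\nabla\cdot U)=\mathcal N(U),
\end{equation}
where $c_1>c_2>0$ are the speeds of pressure and shear waves. The quasilinear term $\mathcal N$ is given in Section \ref{main}.

For small smooth data in 3D, singularity formation goes back to John \cite{John}, and global existence under a null condition is due to Agemi \cite{Agemi} and Sideris \cite{Sideris}. In 2D, the energy method of Hughes--Kato--Marsden \cite{HKM} gives local well-posedness in $H^s$ for $s>3$. An--Chen--Yin obtained ill-posedness, through shock formation, in $H^3(\R^3)$ \cite{ACY3} and in $H^{11/4}(\R^2)$ \cite{ACY2}. An--Chen--Yu \cite{ACYu} went below the classical exponent in 3D for the pressure part, for materials whose shear part decouples and has one more derivative. For the coupled 2D system we know of no earlier result in the range $\frac{11}4<s\le3$. Our conclusion is that \textit{the threshold for 2D elastic waves is not $\frac{11}4$ but $1+\frac{\sqrt{13}}2$.}

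The exponent $\frac{11}4$ comes from the scalar theory. For a 2D wave equation with a metric depending on the gradient of the unknown, Smith--Tataru \cite{ST} proved well-posedness for $s>\frac{11}4$. Lindblad \cite{Lind} showed that the corresponding 3D exponent is sharp, and Ohlmann \cite{Ohl} adapted his example to 2D, up to a logarithm. If one uses only the regularity of the metric, and not the equation that it solves, Strichartz estimates lose derivatives, see Bahouri--Chemin \cite{BC} and Tataru \cite{Tat}. Tataru's loss corresponds here to $s>\frac{17}6$. Schippa--Schnaubelt \cite{SS} combined his estimates with a diagonalization for the 2D Maxwell system.

Several earlier ideas enter our proofs. Smith--Sogge \cite{SSogge} and Smith--Tataru \cite{STc} used prescribed rough metrics as waveguides to disprove Strichartz estimates. Here the waveguide has to be produced by the solution itself. Norm inflation by comparison with a dispersionless model is due to Christ--Colliander--Tao \cite{CCT}, and we make the comparison with Dafermos' relative energy \cite{Daf}. For well-posedness we use interaction Morawetz functionals \cite{CKSTT}, with directional weights in the spirit of Planchon--Vega \cite{PV}, frequency localization as in Ifrim--Tataru \cite{IT1}, and the broad--narrow argument of Bourgain--Guth \cite{BG}.

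\subsection{Background and main results}\label{main}
We take the nonlinearity of \cite{ACY2}, which is the quadratic part of the equations for a general isotropic stored energy:
\begin{equation}\label{N}
\begin{split}
\mathcal N(U)={}&\sigma_0\nabla(\nabla\cdot U)^2+\sigma_1\big[\nabla(\nabla^\perp\cdot U)^2+2\nabla^\perp(\nabla\cdot U\,\nabla^\perp\cdot U)\big]\\
&+\sigma_2\nabla Q_{12}(U_1,U_2)+\sigma_2\big(Q_{12}(\nabla\cdot U,U_2),\,Q_{12}(U_1,\nabla\cdot U)\big)^\top.
\end{split}
\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$, $Q_{12}(f,g)=\partial_1f\partial_2g-\partial_2f\partial_1g$, and $\sigma_0,\sigma_1,\sigma_2$ are material constants. We write
\[
G=\nabla U=(\partial_jU_i)_{ij},\qquad v=(\nabla U,\partial_tU),\qquad \Hs=H^s(\R^2)\times H^{s-1}(\R^2).
\]
For $s>2$, an \textit{$H^s$ solution} on $[0,T]$ is a distributional solution with $(U,\partial_tU)\in L^\infty([0,T];\Hs)$. Its \textit{norm} is the norm in this space.

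\begin{thm}\label{thm}
Let $s_*=1+\frac{\sqrt{13}}2$, and consider the system \eqref{elas}--\eqref{N}.

\textup{(a) Ill-posedness.} Assume that $\sigma_0\ne0$ and $(\sigma_1,\sigma_2)\ne(0,0)$, and let $2<s<s_*$.
\begin{enumerate}
\item For every $\eta>0$ there are $C_c^\infty$ data, of $\Hs$ norm at most $\eta$, that have no $H^s$ solution on $[0,\eta]$ of norm at most $1/\eta$.
\item There are compactly supported data, arbitrarily small in $\Hs$ and smooth outside one point, that have no $H^s$ solution on $[0,T]$ for any $T>0$.
\item The data that have no $H^s$ solution for any $T>0$ form a dense $G_\delta$ subset of $\Hs$.
\end{enumerate}

\textup{(b) Well-posedness.} For any $\sigma_0,\sigma_1,\sigma_2$ there is $\epsilon_0>0$ with the following property. Given $s>s_*$ and $M_0>0$, there is $T>0$ such that all data with $\Hs$ norm at most $M_0$ and $\|\nabla U(0)\|_{L^\infty}\le\epsilon_0$ have a unique $H^s$ solution on $[0,T]$. It satisfies $\nabla v\in L^4([0,T];L^\infty)$, belongs to $C([0,T];\Hs)$, and depends continuously on the data in that space.
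\end{thm}

\begin{rmk}
Part \textup{(a)} covers all the materials of \cite{ACY2}, where $\sigma_0\sigma_1\neq0$ is assumed. Some coupling is necessary. If $\sigma_1=\sigma_2=0$, then $\nabla^\perp\cdot U$ solves a linear equation and $\nabla\cdot U$ solves a scalar one, to which \cite{ST} applies for $s>\frac{11}4$.
\end{rmk}

\begin{rmk}
The proofs allow higher-order terms in the stored energy. With such terms, \textup{(b)} always holds and \textup{(a)} holds when $\sigma_0\sigma_2\ne0$. An example is the St.~Venant--Kirchhoff material, for which $\sigma_0=\frac32c_1^2$ and $\sigma_2=-c_1^2-c_2^2$.
\end{rmk}

\begin{rmk}
We do not settle the endpoint $s=s_*$. Also, unlike \cite{ACY2}, we do not claim that a shock forms from smooth data. In \textup{(a)(1)}, the smooth solution either breaks down by time $\eta$ or reaches a norm larger than $1/\eta$.
\end{rmk}

\subsection{Strategy of the proof}
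Let $c_1=1$. A pressure pulse whose strain and length are both $\lambda^{-1}$ steepens in unit time, unless it disperses first. In a uniform medium it must have width $\lambda^{-1/2}$ to avoid dispersing, and this leads to the exponent $\frac{11}4$. Since shear waves are slower, a shear front whose unit normal $n$ has $n_1=c_2$ can contain the moving point $(t,0)$ at all times. For the pulse, such a front is a waveguide. With strain $\omega/\lambda$ and thickness $1/k$, where $k=\sqrt{\lambda\omega}$, it confines the pulse to width $1/k$. The $H^s$ norms of the pulse and of the guide are
\[
\lambda^{s-\frac52}k^{-\frac12}\qquad\text{and}\qquad \omega\lambda^{-1}k^{s-\frac32}.
\]
One can choose $\omega$ to make both small exactly when $s<s_*$. The trapped pulse passes through many foci, and the resulting phase shifts tend to average out its nonlinearity. We therefore modulate the guide so that the linear evolution is close to the identity most of the time. The pulse then follows Burgers' equation.

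For well-posedness, the $L^4L^\infty$ norm of a wave is controlled by the number of times that two nearly parallel rays cross. A Morawetz functional counts these crossings, with an error given by the variation of the force that bends the rays. This force is the derivative of $G$ along the wave front. A second use of the same functional shows that, in $L^2$ along rays, it is half a derivative better than Sobolev embedding predicts. The resulting Strichartz loss gives $s>s_*$.

\subsection{Organization of the paper}
Section \ref{pre} contains the relative energy inequality and the decomposition into half-waves. We construct the shear wave in Section \ref{data} and the pressure pulse in Section \ref{steep}, and we prove part (a) in Section \ref{ill}. Section \ref{bil} establishes the bilinear estimates, from which part (b) is deduced in Section \ref{well}. The notation of Sections \ref{data}--\ref{ill} is independent of that of Sections \ref{bil}--\ref{well}.

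\section{Wave decomposition}\label{pre}
\textit{Variational form.} Put $\sd=\operatorname{tr}G$ and $\sr=G_{21}-G_{12}$. We work with the more general system
\begin{equation}\label{sys}
\mathcal P(U):=\partial_t^2U-\dv W'(\nabla U)=0,\qquad W(G)=\frac{c_2^2}2|G|^2+\frac{c_1^2-c_2^2}2\sd^2+W_3(G)+O(|G|^4),
\end{equation}
where $W$ is smooth and $W_3$ is any cubic form. Its linear part $\mathcal L$ is the left side of \eqref{elas}. The system \eqref{elas}--\eqref{N} is the case with no remainder and
\begin{equation}\label{W3}
W_3=\frac{\sigma_0}3\sd^3+\sigma_1\sd\,\sr^2+\sigma_2\sd\det G.
\end{equation}

\begin{lem}\label{rel}
There are $\epsilon_1,c_3,C>0$, depending only on $W$, with the following property. Let $U$ solve \eqref{sys}, with $v$ bounded and $\nabla v\in L^\infty L^2$, and let $\tilde U$ be smooth. Let $0<R_0\le\infty$, and suppose that $|G|,|\tilde G|\le\epsilon_1$ for $|x|\le R_0-c_3t'$, $0\le t'\le t$. Then
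\[
\|(v-\tilde v)(t)\|_{L^2(B_{R_0-c_3t})}\le Ce^{C\int_0^t\|\partial_t\tilde G\|_{L^\infty}}\Big(\|(v-\tilde v)(0)\|_{L^2(B_{R_0})}+\int_0^t\|\mathcal P(\tilde U)\|_{L^2}\Big).
\]
\end{lem}
\begin{proof}
Let $Z=U-\tilde U$. Since $W''(0)>0$, the density $\mathsf e=\frac12|\partial_tZ|^2+W(G)-W(\tilde G)-W'(\tilde G):\nabla Z$ is comparable to $|v-\tilde v|^2$. It satisfies
\[
\partial_t\mathsf e=\dv\big[(W'(G)-W'(\tilde G))^\top\partial_tZ\big]+\partial_t\tilde G:\big[W'(G)-W'(\tilde G)-W''(\tilde G)\nabla Z\big]-\mathcal P(\tilde U)\cdot\partial_tZ.
\]
Both brackets are $O(\mathsf e)$. Integrate over the cone and use Gr\"onwall's inequality.
\end{proof}

\textit{Eigenvalues and eigenprojections.} Let $A(G,\xi)$ be the symmetric matrix of the quadratic form $\zeta\mapsto W''(G)[\zeta\otimes\xi,\zeta\otimes\xi]$. For small $G$ and $\xi\ne0$ it has eigenvalues $p_1^2>p_2^2>0$, with projections $\Pi_1,\Pi_2$. The symbols $p_i>0$ and $\Pi_i$ are smooth, real, even and homogeneous in $\xi$, and $p_i(0,\xi)=c_i|\xi|$. Set
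\[
L_i=\partial_t+\ii p_i(G,D),\qquad N(t)=1+\|\nabla v(t)\|_{L^\infty},\qquad\Lambda_\mu(z)=\mu^2\langle\mu z\rangle^{-20}.
\]
If $b(G,\xi)$ is homogeneous of degree $l$ in $\xi$ and $\hat u$ is supported where $|\xi|\sim\mu$, then
\begin{equation}\label{kernel}
b(G,D)u(x)=\int k(G(x),z)u(x-z)\,dz,\qquad|\partial_G^nk(G,z)|\lesssim_n\mu^l\Lambda_\mu(z).
\end{equation}
Hence, at frequency $\mu$, operators of degrees $l$ and $l'$ compose as their symbols multiply, up to an error of $L^2$ operator norm $O(\mu^{l+l'-1}\|\nabla G\|_{L^\infty})$.

\textit{Decomposition into half-waves.} Let $P_\mu$, $\mu=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections, and write $G_\mu=P_\mu G$. In the rest of this section and in Sections \ref{bil}--\ref{well}, $U$ is an $H^\infty$ solution on $[0,T]$, $T\le1$, with
\begin{equation}\label{H}
|G|\le2\epsilon_0,\qquad\|v\|_{L^\infty H^{s-1}}\le M_1,\qquad\|\nabla v\|_{L^2L^\infty}\le1,\qquad s\ge s_*.
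\end{equation}
Here $\epsilon_0\ll\epsilon_1$ depends only on $W$, and implicit constants may depend on $s$ and $M_1$. A \textit{wave} of frequency $\mu$ is a $\mathbb C^2$-valued function $u$, with $\hat u$ supported in $\mu/4\le|\xi|\le4\mu$, such that for $i=1$ or $i=2$
\[
\|u(t)\|_{L^2}\le1,\qquad\|L_iu(t)\|_{L^2}\le N(t),\qquad0\le t\le T.
\]

\begin{lem}\label{dec}
For each $\mu\ge2$ there are waves $u^1,u^2$ of frequency $\mu$ and a function $\mathcal E$ such that, for every unit vector $e$ and uniformly in time,
\[
|e\cdot\nabla P_\mu v|\lesssim\mu^{1-s}\sum_i\Lambda_\mu*|e\cdot\nabla u^i|+|\mathcal E|,\qquad\|\mathcal E\|_{L^2}+\mu^{-1}\|\mathcal E\|_{L^\infty}\lesssim\mu^{4-s-s_*}.
\]
\end{lem}
\begin{proof}
Let $U_\mu=P_\mu U$. For smooth $F$ we have the standard estimate $\|[P_\mu,F(G)]\nabla G\|_{L^2}\lesssim\mu^{1-s}\|\nabla G\|_{L^\infty}\|G\|_{H^{s-1}}$, see \cite[Chapter 2]{BCD}. Thus $\|\partial_t^2U_\mu+A(G,D)U_\mu\|_{L^2}\lesssim N\mu^{1-s}$. The truncation $G^\mu=\sum_{j\le\mu}G_j$ satisfies
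\[
\|\nabla_{t,x}G^\mu\|_{L^\infty}+\mu\|G-G^\mu\|_{L^\infty}\lesssim N,\qquad\|\nabla G^\mu\|_{L^\infty}\lesssim\mu^{3-s_*}.
\]
With $\tilde P_\mu$ a slightly wider projection, put
\[
\tilde u^i=\tilde P_\mu\big[\Pi_i(G^\mu,D)\partial_tU_\mu-\ii(p_i\Pi_i)(G^\mu,D)U_\mu\big].
\]
Since $\Pi_iA=p_i^2\Pi_i$, the composition rule gives $\|L_i\tilde u^i\|_{L^2}\lesssim N\mu^{1-s}$. So $u^i=\tilde u^i/(C\mu^{1-s})$ is a wave. Real even symbols preserve real functions, hence
\[
\partial_tU_\mu=\sum_i\Re\tilde u^i,\qquad\partial_jU_\mu=-\tilde P_\mu\sum_i\Big(\frac{\ii\xi_j}{p_i}\Big)(G^\mu,D)\Im\tilde u^i+O_{L^2}(\mu^{3-s-s_*}).
\]
Apply $e\cdot\nabla$ and use \eqref{kernel}. The derivative of the remainder, and the terms in which the derivative falls on $G^\mu$, are localized at frequency $\mu$ and are $O(\mu^{4-s-s_*})$ in $L^2$. Bernstein's inequality gives the $L^\infty$ bound.
\end{proof}

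\section{Construction of initial data}\label{data}
In Sections \ref{data}--\ref{ill} we fix $2<s<s_*$ and rescale time so that $c_1=1$. Our data will be those of an approximate solution, made of a shear wave and a pressure pulse. Put
\[
n=\big(c_2,\sqrt{1-c_2^2}\big),\quad E=e_1\otimes e_1,\quad\ell(G)=W'''(0)[E,E,G],\quad\ell'(G)=W'''(0)[e_2\otimes e_1,E,G].
\]
We assume that
\begin{equation}\label{nondeg}
\ell(E)\ne0,\qquad\ell(n^\perp\otimes n)\ne0.
\end{equation}
The first condition is genuine nonlinearity of pressure waves. The second says that a shear wave with normal $n$ changes their speed.

\textit{Choice of parameters.} Since $4s^2-8s-9<0$, we can fix $\gamma$ with
\[
\max(0,4s-11)<\gamma<\frac{s-2}{s+1}.
\]
Then $\gamma<2\sqrt{13}-7<\frac29$. For large $\lambda$ set
\[
\omega=\lambda^\gamma,\quad k=\sqrt{\lambda\omega},\quad M=\lambda^\delta,\quad\kappa=\frac kM,\quad a=\frac{M^2\omega}\lambda,\quad b=\frac2{\ell(E)\lambda},\quad m=\lambda^{s-\frac52}k^{-\frac12},
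\]
and use the variables $\theta=\lambda(x_1-t)$, $y=kx_2$. Writing $\approx$ for equality up to powers of $M$, we have
\begin{equation}\label{small}
\begin{gathered}
m=\lambda^{\frac{4s-11-\gamma}4},\qquad\frac{a\kappa^{s-3/2}}m\approx\lambda^{\frac{(s+1)\gamma-s+2}2},\qquad ka\approx\frac{\omega^2}\kappa\approx\frac{\lambda\kappa a^2}\omega\approx\lambda^{\frac{3\gamma-1}2},\\
\omega^{\frac12}\kappa a\approx\lambda^{\frac{4\gamma-1}2},\qquad\lambda^{\frac32}ka^3\approx\lambda^{\frac{7\gamma-2}2},\qquad\lambda\omega^{\frac12}\kappa^2a^3\approx\lambda^{\frac{9\gamma-2}2}.
\end{gathered}
\end{equation}
All these exponents are negative. We fix $\delta\in(0,\gamma)$ so small that each quantity in \eqref{small} is $O(M^{-2})$. Then we fix an integer $J\ge3$ with $\omega M^{2-J}\to0$.

\begin{prop}[The waveguide]\label{guide}
Let $K$ be a smooth real periodic function. For large $\lambda$ there is a smooth $\bar U$ on $[0,1]\times\R^2$, with spatial frequencies $O(\kappa)$, such that uniformly in $t$ as $\lambda\to\infty$,
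\begin{gather}
|\partial_{t,x}^\alpha\bar G|\lesssim\kappa^{|\alpha|}a\quad(|\alpha|\le2),\qquad\|\bar v(t)\|_{H^{s-1}}+\|\bar U(0)\|_{L^2}=o(m),\label{g1}\\
\|\mathcal P(\bar U)(t)\|_{L^2}=o(\lambda^{-\frac32}k^{-\frac12}),\label{g2}\\
|\lambda\ell(\bar G)-\omega K(\omega t)y^2|\le o(1)\,(1+|\theta|+|y|)^J.\label{g3}
\end{gather}
\end{prop}
\begin{proof}
We use the norms $\|U\|_{(1)}=\sup_t\|\hat v(t)\|_{L^1}$ and $\|U\|_{(2)}=\kappa^{1/2}\sup_t\|v(t)\|_{L^2}$. By the \textit{trace} of $U$ we mean $\ell(\nabla U)$ restricted to the plane $x_1=t$.

\textit{Step 1. Free shear waves with a given trace.} For $0\le l<J$ choose $f_l$ with $\hat f_l\in C_c^\infty((1,2))$ and $f_l(z)=z^l+O(|z|^J)$. This prescribes finitely many moments of $\hat f_l$. Given $(\tau,\zeta)$, define $\xi$ by
\[
\xi_2=\kappa\zeta,\qquad\xi_1-c_2|\xi|=\tau.
\]
Note that $\partial\tau/\partial\xi_1\sim1$. If $1<\zeta<2$ and $|\tau|\le2\omega^2$, then $|\xi|\sim\kappa$ and $\xi/|\xi|=n+o(1)$. So $|\ell(\xi^\perp\otimes\xi)|\sim\kappa^2$ by \eqref{nondeg}. For real $h(t)$ with $\hat h$ supported in $|\tau|\le2\omega^2$, let
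\[
S_l[h]=\Re\iint\frac{\xi^\perp}{\ii\,\ell(\xi^\perp\otimes\xi)}e^{\ii(x\cdot\xi-c_2|\xi|t)}\hat h(\tau)\hat f_l(\zeta)\,\frac{d\tau\,d\zeta}{4\pi^2}.
\]
Then $\mathcal LS_l[h]=0$, and the trace of $S_l[h]$ is $h(t)\Re f_l(\kappa x_2)$. Moreover, with $Y=\partial_t+\partial_1$,
\[
\|S_l[h]\|_{(1)}\lesssim\|\hat h\|_{L^1},\qquad\|S_l[h]\|_{(2)}\lesssim\|h\|_{L^2},\qquad YS_l[h]=S_l[h'].
\]
Multiply $K(\omega t)$ by a fixed cutoff equal to $1$ on $[0,1]$, and truncate smoothly at frequency $M\omega$. The Fourier coefficients of $K$ decay rapidly, so the result $h_*$ satisfies $\|\hat h_*\|_{L^1}+\|h_*\|_{L^2}\lesssim1$ and $|h_*-K(\omega t)|\lesssim M^{-J}$ on $[0,1]$. Put $S=aS_2[h_*]$. Then $\|S\|_{(1)}+\|S\|_{(2)}\lesssim a$ and $\|YS\|_{(1)}\lesssim M\omega a$. The trace of $\lambda S$ is $\omega K(\omega t)y^2+O(\omega M^{2-J}\langle y\rangle^J)$.

\textit{Step 2. Correction of the trace.} Let $\mathcal D(U,U')$ solve $\mathcal L\mathcal D=\frac12\dv W'''(0)[\nabla U,\nabla U',\cdot]$ with zero data. For inputs with frequencies $O(\kappa)$, Duhamel's formula gives
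\begin{equation}\label{duh}
\|\mathcal D(U,U')\|_{(i)}\lesssim\kappa\|U\|_{(1)}\|U'\|_{(i)},\qquad i=1,2.
\end{equation}
So $Z=\mathcal D(S,S)$ has $\|Z\|_{(1)}\lesssim\kappa a^2$. The function $YZ-2\mathcal D(YS,S)$ is the free wave with data $(0,\mathcal LZ(0))$. Hence $\|YZ\|_{(1)}\lesssim M\omega\kappa a^2$. By Taylor's formula in $x_2$, the trace of $Z$ is
\[
\sum_{l<J}h_l(t)(\kappa x_2)^l+O(\kappa a^2|\kappa x_2|^J),\qquad|h_l|\lesssim\kappa a^2,\quad|h_l'|\lesssim M\omega\kappa a^2.
\]
Extend $h_l$ to a function supported in $[-1,2]$ with the same bounds, and let $\tilde h_l$ be its smooth truncation at frequency $\omega^2$. Then $|h_l-\tilde h_l|\lesssim M\kappa a^2/\omega$. Since $\|\hat h\|_{L^1}^2\lesssim\|h\|_{L^2}\|h'\|_{L^2}$, the free wave $S'=-\sum_lS_l[\tilde h_l]$ satisfies
\[
\|S'\|_{(1)}+\|S'\|_{(2)}\lesssim(M\omega)^{\frac12}\kappa a^2=o(a).
\]
By \eqref{small} and the choice of $J$, the trace of $\lambda(Z+S')$ is $o(1)\langle y\rangle^J$.

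\textit{Step 3. Iteration.} Let $U^0=S+S'$ and $U^{q+1}=U^0+\mathcal D(U^q,U^q)$. By \eqref{duh}, $\|U^{q+1}-U^q\|_{(i)}\lesssim_qa(\kappa a)^{q+1}$. Fix $q\ge1$ with $(\kappa a)^q\le a$, and set $\bar U=U^q$. Then $\|\bar U\|_{(i)}\lesssim a$. This gives \eqref{g1}, if we use the equation for $\partial_t^2\bar U$ and note that $\bar U(0)=U^0(0)$ has frequencies $\sim\kappa$. The iteration error and the cubic terms of \eqref{sys} give $\|\mathcal P(\bar U)\|_{L^2}\lesssim\kappa^{1/2}a^3$, which proves \eqref{g2}. Finally,
\[
\|\bar U-S-S'-Z\|_{(1)}\lesssim\kappa a\|U^{q-1}-S\|_{(1)}\lesssim(M\omega)^{\frac12}\kappa^2a^3=o(\lambda^{-1}).
\]
This proves \eqref{g3} on the plane $\theta=0$. Leaving that plane changes $\lambda\ell(\bar G)$ by $O(\kappa a|\theta|)$.
\end{proof}

\section{Steepening of the pressure pulse}\label{steep}
\subsection{The profile equation}
In the waveguide, the profile $V(t,\theta,y)$ of the pulse should solve a Khokhlov--Zabolotskaya equation with a potential:
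\[
\mathcal M(V):=\partial_tV+\frac\omega2\big(\partial_\theta^{-1}\partial_y^2+K(\omega t)y^2\partial_\theta\big)V+V\partial_\theta V=0.
\]
We choose $K$ so that the large linear term has almost no effect.

Fix $B_0\in C_c^\infty(\R^2)$ with $\partial_\theta B_0\ge-1$ everywhere and $B_0=-\theta$ on $[-1,1]^2$. Let $B$ solve $\partial_tB+B\partial_\theta B=0$ with $B(0)=B_0$. It is smooth for $t<1$, and it equals $-\theta/(1-t)$ for $|\theta|\le1-t$, $|y|\le1$. Thus $\|\partial_\theta B\|_{L^2}^2\ge4/(1-t)$, while $\|B\|_{L^2}$ is constant. Since $s-1>1$, interpolation gives
\begin{equation}\label{burg}
\big\||D_\theta|^{s-1}B(t)\big\|_{L^2}\to\infty\qquad\text{as }t\uparrow1.
\end{equation}
For a compact symmetric set $\Sigma\subset\R\setminus\{0\}$, let $\mathcal S_\Sigma$ be the space of real Schwartz functions of $(\theta,y)$ whose $\theta$-frequencies lie in $\Sigma$.

\begin{lem}\label{prof}
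Let $0<t_1<1$, $C_0=1+\sup_{t\le t_1}\|\partial_\theta B\|_{L^\infty}$ and $\varepsilon>0$. There are $P>0$, a set $\Sigma$, a smooth $P$-periodic $K$, and a smooth map $\mathcal V:[0,t_1]\times(\R/P\mathbb Z)\to\mathcal S_\Sigma$ with the following property. Whenever $\omega t_1\in P\mathbb N$, the function $V(t)=\mathcal V(t,\omega t)$ satisfies
\[
\int_0^{t_1}\|\mathcal M(V)\|_{L^2}\,dt\le\varepsilon,\qquad\int_0^{t_1}\|\partial_\theta V\|_{L^\infty}\,dt\le C_0,\qquad\max_{t=0,t_1}\|V(t)-B(t)\|_{H^2}\le\varepsilon.
\]
\end{lem}
\begin{proof}
Removing very low and very high $\theta$-frequencies from $B$ gives $\tilde B(t)\in\mathcal S_\Sigma$, as close to $B$ in $C^1([0,t_1];H^3)$ as we wish. We fix $\tilde B$ so that, for $t\le t_1$,
\[
\|\tilde B-B\|_{H^2}\le\varepsilon,\qquad\|\partial_t\tilde B+\tilde B\partial_\theta\tilde B\|_{L^2}\le\tfrac\varepsilon2,\qquad\|\partial_\theta\tilde B\|_{L^\infty}\le C_0-\tfrac12.
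\]
Let $\mathcal A=\frac12(\partial_\theta^{-1}\partial_y^2+y^2\partial_\theta)$. At $\theta$-frequency $\nu$ it equals $\frac\ii2\operatorname{sgn}(\nu)(-|\nu|^{-1}\partial_y^2+|\nu|y^2)$. This is a dilated harmonic oscillator, with eigenvalues $\ii\operatorname{sgn}(\nu)(j+\frac12)$. So $e^{-\varphi\mathcal A}$ acts smoothly on $\mathcal S_\Sigma$, preserves the $L^2$ norm, and is $4\pi$-periodic in $\varphi$.

Given a smooth $\rho(\tau)>0$, put $\varphi(\tau)=\int_0^\tau\rho^{-2}$, $K=\rho^{-4}-\rho''/\rho$, and
\[
\mathcal T(\tau)F(\theta,y)=\rho^{-\frac12}\big(e^{-\varphi\mathcal A}F\big)\Big(\theta+\frac{\rho'}{2\rho}y^2,\ \frac y\rho\Big).
\]
This is the classical lens transform. It preserves $\mathcal S_\Sigma$ and the $L^2$ norm, and direct differentiation gives
\[
\partial_\tau\mathcal TF+\tfrac12\big(\partial_\theta^{-1}\partial_y^2+K(\tau)y^2\partial_\theta\big)\mathcal TF=0.
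\]

For small $h>0$ let $P=h+h^2$. Fix $0\le\psi\in C_c^\infty((0,1))$ with integral $1$, and define a $P$-periodic $\rho$ by
\[
\rho(\tau)^{-2}=1+\frac{4\pi-P}{h^2}\,\psi\Big(\frac{\tau-h}{h^2}\Big),\qquad0\le\tau\le P.
\]
Then $\varphi(P)=4\pi$, so $\mathcal T$ is $P$-periodic, and $\mathcal T(0)=I$. Set $\mathcal V(t,\tau)=\mathcal T(\tau)\tilde B(t)$. Then $V=\tilde B$ at $t=0,t_1$, and $\mathcal M(V)=\mathcal T(\omega t)\partial_t\tilde B+V\partial_\theta V$.

In what follows, constants depend on $\tilde B$ but not on $h$ or $\omega$. If $\omega t\in[0,h]+P\mathbb Z$, then $\mathcal T(\omega t)=e^{-\varphi\mathcal A}$ with $0\le\varphi\le h$. So $\|\mathcal M(V)\|_{L^2}\le\frac\varepsilon2+O(h)$ and $\|\partial_\theta V\|_{L^\infty}\le C_0-\frac12+O(h)$. The other times have total measure at most $h$. At those times both norms are $O(\rho^{-1/2})=O(h^{-1/2})$, so they contribute $O(h^{1/2})$ to the integrals. It remains to take $h$ small.
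\end{proof}

\subsection{The approximate solution}
Fix $t_1$ and $\varepsilon\le1$. Take $K,V$ from Lemma \ref{prof} and $\bar U$ from Proposition \ref{guide}, and let $\lambda\to\infty$ subject to $\omega t_1\in P\mathbb N$. The range of $\mathcal V$ is compact in the Schwartz space. Hence there is an even multiplier $\chi_*\in C_c^\infty(\R\setminus\{0\})$, independent of $\lambda$, such that $\Xi=\chi_*(D_\theta)(V\partial_\theta V)$ satisfies $\|\Xi-V\partial_\theta V\|_{L^2}\le\varepsilon$ for all $t$. Define
\[
\tilde U=\bar U+\nabla\Psi+\Gamma e_2,\qquad\Psi=\frac b{\lambda^2}\partial_\theta^{-2}V,\qquad\Gamma=\frac b{(1-c_2^2)\lambda}\Big(\ell'(\bar G)\,\partial_\theta^{-1}V+b\,\ell'(E)\,\partial_\theta^{-2}\Xi\Big).
\]
In particular, $\tilde G_{11}=\bar G_{11}+bV$.

\begin{prop}\label{app}
We have $\|\tilde G\|_{L^\infty}=o(1)$. There is $C$, independent of $t_1$ and $\varepsilon$, such that for large $\lambda$
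\[
\int_0^{t_1}\|\mathcal P(\tilde U)\|_{L^2}\le C\varepsilon\lambda^{-\frac32}k^{-\frac12},\qquad\int_0^{t_1}\|\partial_t\tilde G\|_{L^\infty}\le CC_0,\qquad\|(\tilde U,\partial_t\tilde U)(0)\|_{\Hs}\le Cm.
\]
\end{prop}
\begin{proof}
Write $\mathcal O(\beta)$ for a function bounded by $C_l\,\beta\,(1+|\theta|+|y|)^{-l}$ for every $l$, with $C_l$ independent of $\lambda$. Its norm in $L^2(dx)$ is $O(\beta(\lambda k)^{-1/2})$. Note that $\partial_t^jV=\mathcal O(\omega^j)$ at fixed $(\theta,y)$, and that $|b|\lesssim a\le k/\lambda$ and $\omega k/\lambda\le ka$. By \eqref{g1}, the difference $H=\tilde G-\bar G$ satisfies $H=bVE+\mathcal O(k|b|/\lambda)$ and
\[
\partial_1H=\lambda b\,\partial_\theta V\,E+\mathcal O(k|b|),\qquad\partial_tH=-\lambda b\,\partial_\theta V\,E+\mathcal O(k|b|),\qquad\partial_2H=\mathcal O(k|b|).
\]
This gives the bounds for $\tilde G$ and $\partial_t\tilde G$. At $t=0$, the leading terms of $\tilde v-\bar v$ are $\pm bV(0)$, with $H^{s-1}$ norm $\lesssim m\|V(0)\|_{H^2}$. The other terms are smaller by a factor $O(k/\lambda)$, and so is $\|(\tilde U-\bar U)(0)\|_{L^2}$. Together with \eqref{g1}, this gives the bound for the data.

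For the residual, we have $\mathcal L\nabla\Psi=\nabla(\partial_t^2-\Delta)\Psi$ and $k^2/\lambda=\omega$. Hence
\begin{align*}
\mathcal L\nabla\Psi&=-b\big(2\partial_tV+\omega\partial_\theta^{-1}\partial_y^2V\big)e_1+\mathcal O(ka|b|),\\
\mathcal L(\Gamma e_2)&=\lambda b\big(\ell'(\bar G)\partial_\theta V+b\,\ell'(E)\Xi\big)e_2+\mathcal O(ka|b|).
\end{align*}
Let $\mathcal Q(G)=W'(G)-W''(0)G$. The chain rule gives
\[
\dv\big[\mathcal Q(\bar G+H)-\mathcal Q(\bar G)\big]=\lambda b\,\partial_\theta V\,\big[\ell(\bar G+bVE)e_1+\ell'(\bar G+bVE)e_2\big]+\mathcal O(ka|b|).
\]
Indeed, derivatives of $\bar G$ contribute $\mathcal O(\kappa a|b|)$, the remainders in $H$ and $\nabla H$ contribute $\mathcal O(ka|b|)$, and the cubic terms contribute $\mathcal O(\lambda a^2|b|)$. Using \eqref{g3}, $\lambda b\,\ell(E)=2$ and $ka\to0$, we obtain
\[
\mathcal P(\tilde U)=\mathcal P(\bar U)-2b\,\mathcal M(V)e_1+\lambda b^2\ell'(E)(\Xi-V\partial_\theta V)e_2+o(1)\,\mathcal O(|b|).
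\]
The first bound now follows from \eqref{g2} and Lemma \ref{prof}.
\end{proof}

\section{\texorpdfstring{$H^s$}{Hs} ill-posedness}\label{ill}
We first prove a statement that is local in the data and is unaffected by adding an affine function to $U$.

\begin{prop}\label{infl}
Assume \eqref{nondeg}. For every $\eta>0$ there are data $f\in C_c^\infty(B_\eta)$, with $\|f\|_{\Hs}\le\eta$, such that no solution of \eqref{sys} on $[0,\eta]\times\R^2$ with bounded $v$ satisfies both
\[
(U,\partial_tU)(0)=f\ \text{ on }B_\eta\qquad\text{and}\qquad\|\nabla v\|_{L^\infty H^{s-2}}\le1/\eta.
\]
\end{prop}
\begin{proof}
Let $R_0=c_3+2$, and fix $\chi\in C_c^\infty(\R^2)$ equal to $1$ on $B_{R_0}$. By Proposition \ref{app}, the data $(g_0,g_1)=\chi\cdot(\tilde U,\partial_t\tilde U)(0)$ have $\Hs$ norm at most $C_1m$ for large $\lambda$, where $C_1$ does not depend on $t_1$ or $\varepsilon$. By \eqref{burg} and duality, we can fix $t_1<1$ and $\psi\in\partial_\theta^2C_c^\infty(\R^2)$ with
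\[
\big\||D_\theta|^{1-s}\psi\big\|_{L^2}=1,\qquad\iint B(t_1)\psi\,d\theta\,dy\ge|\ell(E)|\,C_1\eta^{-2}.
\]
We will next take $\varepsilon$ small, and then $\lambda$ large. Define $\Lambda$ by $C_1m\Lambda^{s-2}=\eta$, so that $\Lambda\to\infty$ as $\lambda\to\infty$. The data $f=(\Lambda^{-1}g_0(\Lambda x),g_1(\Lambda x))$ are supported in $B_\eta$ and have norm at most $\eta$.

Suppose that $U'$ is a solution as in the statement. Then $G'$ is H\"older continuous in $x$ by Sobolev embedding, and $\|G'(t)-G'(t')\|_{L^2}\le|t-t'|/\eta$. So $G'$ has a modulus of continuity in $(t,x)$ that depends only on $\eta$ and $s$. The rescaled solution $U(t,x)=\Lambda U'(t/\Lambda,x/\Lambda)$ has the same data as $\tilde U$ on $B_{R_0}$. For large $\lambda$ it satisfies, for $0\le t\le t_1$,
\begin{equation}\label{up}
|G|\le\epsilon_1\ \text{ on }B_{R_0},\qquad\|\nabla G(t)\|_{\dot H^{s-2}}\le\Lambda^{2-s}/\eta=C_1\eta^{-2}m.
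\end{equation}
Lemma \ref{rel} and Proposition \ref{app} give
\[
\|(G-\tilde G)(t_1)\|_{L^2(B_2)}\le C(t_1)\,\varepsilon\,\lambda^{-\frac32}k^{-\frac12}.
\]
Consider
\[
I=\lambda^2k\int(G_{11}-\bar G_{11})(t_1,x)\,\psi\big(\lambda(x_1-t_1),kx_2\big)\,dx.
\]
The test function is supported in $B_2$. Since $\tilde G_{11}-\bar G_{11}=bV$ and $\|V(t_1)-B(t_1)\|_{L^2}\le\varepsilon$, we get
\[
|I|\ge2C_1\eta^{-2}-C(t_1,\psi)\,\varepsilon.
\]
On the other hand, $|\xi|^{1-s}\le|\xi_1|^{1-s}$, so the test function has $\dot H^{1-s}$ norm at most $\lambda^{1-s}(\lambda k)^{-1/2}=(\lambda^2km)^{-1}$. By \eqref{up} and \eqref{g1}, $|I|\le C_1\eta^{-2}+o(1)$. This is a contradiction for small $\varepsilon$ and large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}(a)]
We claim that there are an arbitrarily small matrix $G_0$ and a rotation $Q$ such that the substitution $U=G_0x+QU'$ turns \eqref{elas} into a system \eqref{sys} that satisfies \eqref{nondeg}.

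For \eqref{W3} we have $\ell(G)=2\sigma_0\sd+2\sigma_2G_{22}$. So $\ell(E)=2\sigma_0$ and $\ell(n^\perp\otimes n)=2\sigma_2n_1n_2$. If $\sigma_2\ne0$, we take $G_0=0$ and $Q=I$.

Suppose that $\sigma_2=0$, so that $\sigma_1\ne0$. Up to a multiple of the null Lagrangian $\det G$, which does not affect the equations,
\[
W=\frac{c_1^2}2\sd^2+\frac{c_2^2}2\sr^2+\frac{\sigma_0}3\sd^3+\sigma_1\sd\,\sr^2.
\]
Take $G_0x=\frac{r_0}2x^\perp$ with $r_0\ne0$ small. Let $Q$ be the rotation by the small angle $\beta\ne0$ given by $\tan2\beta=4\sigma_1r_0/(c_1^2-c_2^2)$. Then $(\sd,\sr)=(0,r_0)+Q(\sd',\sr')$, and $Q$ diagonalizes the Hessian of $W$ at $(0,r_0)$. So $U'$ solves a system \eqref{sys} with slightly different speeds. The coefficients of $\sd'^3$ and $\sd'^2\sr'$ in the new cubic form are
\[
\frac{\sigma_0}3\cos^3\beta+\sigma_1\cos\beta\sin^2\beta,\qquad\sin\beta\,\big[(2\sigma_1-\sigma_0)\cos^2\beta-\sigma_1\sin^2\beta\big].
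\]
They are nonzero multiples of $\ell(E)$ and $\ell(n^\perp\otimes n)$, and neither vanishes for small $\beta\ne0$. This proves the claim.

Let $F=(\chi G_0x,0)$, where $\chi\in C_c^\infty$ equals $1$ on $B_2$. Its $\Hs$ norm is as small as we wish. Let $f^\eta$ be the data of Proposition \ref{infl} for the transformed system. For (1), take $F+Qf^{\eta'}$ with $\eta'\ll\eta$. For (2), take
\[
F+Q\sum_{j\ge1}f^{\eta_j}(x-2^{-j}e_1),\qquad\eta_j=8^{-j}\eta,\quad\eta\le\tfrac14.
\]
The balls $B_{\eta_j}(2^{-j}e_1)$ are disjoint and lie in $B_2$. An $H^s$ solution on any $[0,T]$ would contradict Proposition \ref{infl} for large $j$.

For (3), let $E_j$ be the set of data that have an $H^s$ solution on $[0,1/j]$ of norm at most $j$. For such solutions $v$ is bounded and equicontinuous, so $E_j$ is closed by weak compactness and the Arzel\`a--Ascoli theorem. Given any $C_c^\infty$ data, add a translate of $F+Qf^{\eta'}$ with disjoint support, where $F$ and $\eta'$ are small. By Proposition \ref{infl} the sum is not in $E_j$. So $E_j$ is nowhere dense, and Baire's theorem applies.
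\end{proof}

\section{Bilinear estimates}\label{bil}
We return to a solution satisfying \eqref{H}. Write $\|\cdot\|$ for the $L^2(\R^2)$ norm, and put
\[
e_\theta=(\cos\theta,\sin\theta),\qquad X_\theta=e_\theta^\perp\cdot\nabla,\qquad w_r(x)=\frac r{r^2+|x|^2}.
\]
Distances between angles are measured on the circle. A \textit{packet} of frequency $\mu$, direction $\theta$ and aperture $\beta\le1$ is a function with Fourier support in $\mu/4\le|\xi|\le4\mu$, $|\arg\xi-\theta|\le\beta$. A multiplier is \textit{adapted} to these parameters if, as a function of $(\xi\cdot e_\theta/\mu,\ \xi\cdot e_\theta^\perp/(\mu\beta))$, it lies in a fixed bounded subset of $C_c^\infty$. Its kernel then obeys
\begin{equation}\label{adapt}
|\mathcal K(z)|\lesssim\mu^2\beta\big(1+\mu|z\cdot e_\theta|+\mu\beta|z\cdot e_\theta^\perp|\big)^{-20}.
\end{equation}

Fix $0\le\phi\in C_c^\infty((-1,1))$ with integral $1$, and $\chi_0\in C_c^\infty((0,\infty))$ equal to $1$ near $[\frac14,4]$. For a wave $u$ of frequency $\mu$ and $0<\alpha\le1$, define
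\[
u_\theta=u_\theta^\alpha=\Phi_\theta^\alpha(D)u,\qquad\Phi_\theta^\alpha(\xi)=\chi_0\Big(\frac{|\xi|}\mu\Big)\phi\Big(\frac{\arg\xi-\theta}\alpha\Big).
\]
The multipliers $\Phi_\theta^\alpha$ and $\alpha\partial_\theta\Phi_\theta^\alpha$ are adapted with aperture $\alpha$, and
\[
u=\int u_\theta\,\frac{d\theta}\alpha,\qquad\sup_\theta\|u_\theta\|^2+\int\|u_\theta\|^2\,\frac{d\theta}\alpha\lesssim1.
\]

\subsection{Interaction of two packets}
Let $u,u'$ be packets of aperture $\beta$, frequencies $\mu\ge\mu'$ and distinct directions $\theta,\theta'$. Let $i,i'\in\{1,2\}$ and $1/(\mu'\beta)\le r\le R\le\infty$, with $r$ finite. Put $\Delta=c_ie_\theta-c_{i'}e_{\theta'}$, and let $\nu_\psi$ be the rotation of $\Delta/|\Delta|$ by the angle $\psi$. With $\chi$ radial, equal to $1$ on $B_1$ and supported in $B_2$, define
\begin{gather*}
a(x)=\chi\Big(\frac xR\Big)\int_{-\pi/8}^{\pi/8}\arctan\Big(\frac{x\cdot\nu_\psi}r\Big)d\psi,\qquad I=\iint a(x-x')|u(x)|^2|u'(x')|^2\,dx\,dx',\\
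\mathcal S=2\Re\iint a(x-x')\Big[(\bar u\cdot L_iu)(x)\,|u'(x')|^2+|u(x)|^2\,(\bar u'\cdot L_{i'}u')(x')\Big]dx\,dx'.
\end{gather*}

\begin{lem}\label{mor}
If $\epsilon_0$ is small, there are $L,c,C>0$ depending only on $W$ such that, whenever $|\theta-\theta'|\ge L\beta$,
\[
c\beta\iint w_r(x-x')|u(x)|^2|u'(x')|^2\,dx\,dx'\le\frac{dI}{dt}-\mathcal S+C\Big(N+\frac{|\Delta|}R\Big)\|u\|^2\|u'\|^2.
\]
\end{lem}
\begin{proof}
Let $m(x)=\int_{-\pi/8}^{\pi/8}r\,(r^2+(x\cdot\nu_\psi)^2)^{-1}d\psi$. Then
\[
w_r\lesssim m\lesssim(r+|x|)^{-1},\qquad m(x+z)\lesssim(1+|z|/r)^2m(x),\qquad|\nabla a|\lesssim m+1/R,
\]
and $|a|+|x||\nabla a|\lesssim1$. Moreover,
\begin{equation}\label{mono}
Z\cdot\nabla a\ge|Z|\big(m/2-C/R\big)\quad\text{if the angle between $Z$ and $\Delta$ is at most }\pi/8.
\end{equation}

Let $V(G)=\nabla_\xi p_i(G,e_\theta)$. Suppose that $b$ is real and $|\nabla b|\le\mathsf w$, where $\mathsf w(x+z)\lesssim(1+|z|/r)^2\mathsf w(x)$. We claim that
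\begin{equation}\label{cons}
\Big|\frac d{dt}\int b|u|^2-\int V(G)\cdot\nabla b\,|u|^2-2\Re\int b\,\bar u\cdot L_iu\Big|\lesssim\beta\int\mathsf w|u|^2+N\|b\|_{L^\infty}\|u\|^2.
\end{equation}
By homogeneity, $q=p_i-V\cdot\xi$ vanishes to second order on the ray through $e_\theta$. On the support of $\hat u$ it therefore equals $\mu\beta^2$ times a real adapted multiplier, which is smooth in $G$. Let $k(G,z)$ be the kernel of this product, so that $k(G,-z)=\overline{k(G,z)}$. The expression inside the absolute value in \eqref{cons} equals
\[
\int b\,\dv V(G)\,|u|^2-\ii\iint\big[b(x)k(G(x),x-x')-b(x')k(G(x'),x-x')\big]u(x')\cdot\bar u(x)\,dx\,dx'.
\]
We have $|b(x)-b(x')|\lesssim|x-x'|(1+|x-x'|/r)^2\mathsf w(x)$ and $|G(x)-G(x')|\le N|x-x'|$. By \eqref{adapt}, each factor $|x-x'|$ costs $1/(\mu\beta)\le r$. So \eqref{cons} follows from Schur's test.

Apply \eqref{cons} to $u$ with $b=a*|u'|^2$ and $\mathsf w=C(m+1/R)*|u'|^2$, and likewise to $u'$. With $V'=\nabla_\xi p_{i'}(G,e_{\theta'})$, this gives
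\[
\frac{dI}{dt}-\mathcal S\ge\iint\Big[\big(V(G(x))-V'(G(x'))\big)\cdot\nabla a-C\beta\Big(m+\frac1R\Big)-CN\Big]|u(x)|^2|u'(x')|^2\,dx\,dx',
\]
where $\nabla a$ and $m$ are evaluated at $x-x'$. Replacing $G(x')$ by $G(x)$ changes the bracket by $O(N|x-x'||\nabla a|)=O(N)$. Next, $V(G)-V'(G)=\Delta+O(\epsilon_0|\Delta|)$. Indeed, if $i\ne i'$ then $|\Delta|\ge c_1-c_2$, and if $i=i'$ we use that $\nabla_\xi p_i(G,e)-c_ie$ is $O(\epsilon_0)$-Lipschitz in $e$. Finally, $|\Delta|\gtrsim|\theta-\theta'|\ge L\beta$. For large $L$, \eqref{mono} absorbs the term $C\beta m$.
\end{proof}

\subsection{Derivatives along the wave fronts}
In the next estimate, the derivative $X_\theta$ compensates for the poor transversality of nearly parallel waves.

\begin{lem}\label{null}
Let $u,u'$ be waves of frequencies $\mu\ge j\ge2$. Let $\mu^{-1}\le\alpha\le1$, $r=1/(\mu\alpha)$ and $\rho=\max(r,1/j)$. Then
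\[
\int_0^T\!\!\int\!\!\iint w_\rho(x-x')|u^\alpha_\theta(x)|^2|X_\theta u'(x')|^2\,dx\,dx'\,\frac{d\theta}\alpha\,dt\lesssim j^2\log^2\mu+\alpha^2j^3.
\]
\end{lem}
\begin{proof}
For each dyadic $\beta$, take a smooth angular partition of unity $\{P_S\}$ associated with arcs $S$ of length $\sim\beta$, together with wider cutoffs $\tilde P_S$. All of them have aperture at most $10\beta$. A Whitney decomposition of the circle around $\theta$ gives
\[
X_\theta u'=u'_{\theta,0}+\sum_{\beta\ge\alpha}\sum_{S'}m_{\theta,S'}(D)P_{S'}u'.
\]
Here $u'_{\theta,0}$ contains the directions within $O(\alpha)$ of $\theta$. For each $\beta$ there are $O(1)$ arcs $S'$, at distance between $50L\beta$ and $O(\beta)$ from $\theta$, and $m_{\theta,S'}/(j\beta)$ is adapted to $S'$ at frequency $j$. Since $\|u'_{\theta,0}\|\lesssim j\alpha$ and $w_\rho\le j$, the first term contributes $O(\alpha^2j^3)$. There are $O(\log\mu)$ values of $\beta$, so it suffices to show that each contributes $O(j^2)$.

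Fix $\beta$, and let $r_*=\max(r,1/(j\beta))\ge\rho$. We need two weighted bounds. First, if $\mathcal K$ is the kernel of $m_{\theta,S'}/(j\beta)$, then
\begin{equation}\label{wt1}
w_\rho*|\mathcal K|\lesssim w_{r_*}.
\end{equation}
If $r_*=\rho$, this holds because $w_\rho$ varies slowly at scale $\rho$. Otherwise $r_*=1/(j\beta)$. Then it follows from \eqref{adapt}, because the integral of $w_\rho$ over any line is at most $\pi$, and $w_\rho\lesssim w_{r_*}$ outside $B_{r_*/2}$. Second, for any $h$ and $x'$,
\begin{equation}\label{wt2}
\iint w_{r_*}(x-x')|\Phi^\alpha_\theta(D)h(x)|^2\,dx\,\frac{d\theta}\alpha\lesssim\int w_{r_*}(x-x')|h(x)|^2\,dx.
\end{equation}
Indeed, for $x'=0$ the right side is the square of an $H^{-1}$ norm of $\hat h$, at scale $1/r_*$. The map $\xi\mapsto(\Phi^\alpha_\theta(\xi))_\theta\in L^2(d\theta/\alpha)$ is bounded and has gradient $O(r)=O(r_*)$. By duality with $H^1$, multiplication by it is bounded in this norm.

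For $\theta\in S$ we have $u_\theta^\alpha=\Phi_\theta^\alpha(D)\tilde P_Su$. By \eqref{wt1} and \eqref{wt2}, the contribution of $\beta$ is at most a constant times
\begin{equation}\label{pairs}
(j\beta)^2\sum_{S,S'}\int_0^T\!\!\iint w_{r_*}(x-x')|\tilde P_Su(x)|^2|P_{S'}u'(x')|^2\,dx\,dx'\,dt.
\end{equation}
The sum is over pairs separated by at least $20L\beta$, and each arc has $O(1)$ partners. Apply Lemma \ref{mor} to each pair, with aperture $10\beta$, scale $r_*$ and $R=\infty$. By \eqref{kernel} and \eqref{adapt}, the commutators of $p_i(G,D)$ with the angular cutoffs have norm $O(N/\beta)$. Thus
\[
|\mathcal S|\lesssim\frac N\beta\big(\|\tilde P_Su\|^2+\|P_{S'}u'\|^2\big).
\]
We sum over the pairs by orthogonality and use $\int_0^TN\lesssim1$. The sum in \eqref{pairs} is then $O(\beta^{-2})$, as required.
\end{proof}

\subsection{Two packets at a small angle}
Let $u$ be a wave of frequency $\mu\ge2$ for the operator $L_i$. Put
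\[
\gamma_*=4s_*-11=\frac{7-2s_*}{2s_*+1}=2\sqrt{13}-7,\qquad\omega=\mu^{\gamma_*},\qquad\alpha_0=\sqrt{\omega/\mu}.
\]
For $\alpha_0\le\alpha\le1$, let $r=1/(\mu\alpha)$ and $R=\alpha/\omega$, so that $r\le R\le\alpha$. Since $\gamma_*>3-s_*$ and $\mu^{7-2s_*}=\omega^{2s_*+1}$, we have
\begin{equation}\label{num}
\mu^{3-s_*}\le\omega,\qquad R^{s_*-\frac52}\le\alpha\omega.
\end{equation}
The second inequality is an equality at $\alpha=\alpha_0$. We now show that $u_\theta$ is transported in $\theta$, with an angular velocity $-\Omega_\theta$ that is almost constant on balls of radius $R$.

\begin{lem}\label{trans}
There are a real function $\Omega_\theta(t,x)$ and nonnegative functions $g_\theta(t,x)$, $\tilde u_\theta(t,x)$, with $\|\tilde u_\theta(t)\|\lesssim1$, such that
\begin{gather}
|L_iu_\theta-\Omega_\theta\partial_\theta u_\theta|\lesssim(N^2+g_\theta/\alpha)\,\tilde u_\theta,\label{t1}\\
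|\Omega_\theta|+|\partial_\theta\Omega_\theta|\lesssim N,\qquad|\Omega_\theta(x')-\Omega_\theta(x)|\lesssim g_\theta(x)+\alpha N^2\quad\text{for }|x-x'|\le2R,\label{t2}\\
\|g_\theta u_\theta\|_{L^2(dt\,dx\,d\theta/\alpha)}\lesssim\alpha\omega\log\mu.\label{t3}
\end{gather}
\end{lem}
\begin{proof}
With $j$ dyadic and $\rho_j=\max(r,1/j)$, define
\begin{gather*}
g_{j,\theta}=\big(j\,w_{\rho_j}*|X_\theta G_j|^2\big)^{\frac12},\qquad g_\theta=\sum_{j\le\mu}\min(1,jR)\,g_{j,\theta},\\
G^\flat=\sum_{j\le1/R}G_j,\qquad\Omega_\theta=\partial_Gp_i(G,e_\theta):X_\theta G^\flat.
\end{gather*}

\textit{Proof of \eqref{t3}.} We use Lemma \ref{dec} at frequency $j\ge2$ with $s=s_*$, the bound $w_{\rho_j}*\Lambda_j\lesssim w_{\rho_j}\le j$, and Lemma \ref{null}. They give
\[
\|g_{j,\theta}u_\theta\|_{L^2(dt\,dx\,d\theta/\alpha)}\lesssim j^{\frac52-s_*}\log\mu+\alpha j^{3-s_*}+j^{5-2s_*}.
\]
The last term comes from $\mathcal E$ and is smaller than the first. For $j=1$ the bound is trivial. Since $\frac52<s_*<3$, summation in $j$ gives $R^{s_*-5/2}\log\mu+\alpha\mu^{3-s_*}$. Now use \eqref{num}.

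\textit{Proof of \eqref{t2}.} A function $h$ with frequencies $O(j)$ satisfies $|h|^2+j^{-2}|\nabla h|^2\lesssim\Lambda_j*|h|^2$. For $j\le1/R$ we have $\rho_j=1/j$, and therefore $|\nabla X_\theta G_j(x')|\lesssim j(1+j|x-x'|)g_{j,\theta}(x)$. Summing in $j$, we get
\begin{equation}\label{low}
|X_\theta G^\flat(x')-X_\theta G^\flat(x)|\lesssim(1+|x-x'|/R)^2g_\theta(x).
\end{equation}
This implies \eqref{t2}, because $|\nabla G^\flat|\lesssim N$ and $R\le\alpha$.

\textit{Proof of \eqref{t1}.} Write $e=e_\theta$. For $y\in\R$,
\[
\int_{|y'|\le|y|}\Lambda_j(x-y'e^\perp-x')\,dy'\lesssim r(1+|y|/r)^3\,j\,w_{\rho_j}(x-x').
\]
For $j\le1/r$ this follows from the pointwise size of $\Lambda_j$. For $j>1/r$ we use that the left side is $O(j(1+jd)^{-19})$, where $d$ is the distance from $x'$ to the segment. By Cauchy--Schwarz along the segment,
\[
|G_j(x)-G_j(x-ye^\perp)|\lesssim r(1+|y|/r)^2g_{j,\theta}(x).
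\]
We use this for $1/R<j\le\mu$. We use \eqref{low} for $j\le1/R$, and $\|G_j\|_{L^\infty}\lesssim N/j$ for $j>\mu$. For $z=z_1e+z_2e^\perp$ we obtain
\begin{equation}\label{tay}
|G(x)-G(x-z)-z_2X_\theta G^\flat(x)|\lesssim N(|z_1|+1/\mu)+r(1+|z_2|/r)^3g_\theta(x).
\end{equation}
Let $\mathcal K$ be the kernel of $\Phi_\theta=\Phi^\alpha_\theta$, and let $k$ be the kernel of $p_i$ in \eqref{kernel}. Then
\[
[p_i(G,D),\Phi_\theta(D)]u(x)=\iint\mathcal K(z)\big[k(G(x),z')-k(G(x-z),z')\big]u(x-z-z')\,dz\,dz'.
\]
Replace the bracket by $z_2\,\partial_Gk(G(x),z'):X_\theta G^\flat(x)$. The second-order Taylor remainder is $O(\mu\Lambda_\mu(z')N^2|z|^2)$. By \eqref{tay} and \eqref{adapt}, the total error is bounded by $\mu r^2N^2+N+\mu rg_\theta(x)$ times the convolution of $|u|$ with a kernel bounded in $L^1$. Since $\mu r^2\le1$ and $\mu r=1/\alpha$, this error is of the form allowed in \eqref{t1}.

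On the support of $\hat u$, the Fourier transform of $z_2\mathcal K$ is
\[
\ii\,e^\perp\cdot\nabla_\xi\Phi_\theta=-\ii\,\frac{\xi\cdot e}{|\xi|^2}\,\partial_\theta\Phi_\theta.
\]
By homogeneity, $\partial_Gp_i(G,\xi)\,(\xi\cdot e)/|\xi|^2-\partial_Gp_i(G,e)$ vanishes on the ray through $e$. Its product with $\partial_\theta\Phi_\theta$ is therefore adapted. So the main term is $-\ii\,\Omega_\theta\partial_\theta u_\theta$, up to an error $O(N)$ in $L^2$. As $L_iu_\theta=\Phi_\theta(D)L_iu+\ii[p_i(G,D),\Phi_\theta(D)]u$, we obtain \eqref{t1}.
\end{proof}

\begin{prop}\label{bilin}
Let $\alpha_0\le\alpha\le1$ and $L\alpha\le|d|\le\min(K\alpha,\pi)$. Then
\[
\int_0^T\!\!\int\big\||u_\theta^\alpha|\,|u_{\theta+d}^\alpha|\big\|_{L^\infty}^2\,\frac{d\theta}\alpha\,dt\lesssim_K\mu^3\omega\log\mu.
\]
\end{prop}
\begin{proof}
Let $n_\theta=|u_\theta|^2$. Apply Lemma \ref{mor} to $u_\theta$ and $u_{\theta+d}$, with $i'=i$ and the present $r$ and $R$. Then $|\Delta|/R\lesssim_K\omega$. The weight $a_\theta$ is the rotation of $a_0$ by $\theta$, so $|\partial_\theta a_\theta|\lesssim|x||\nabla a_\theta|\lesssim1$.

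Insert \eqref{t1} into the source term $\mathcal S_\theta$. On the support of $a_\theta(x-x')$, \eqref{t2} gives
\[
|\Omega_{\theta+d}(x')-\Omega_\theta(x)|\lesssim_Kg_{\theta+d}(x')+\alpha N^2.
\]
Also $\|\partial_\theta u_{\theta+d}\|\lesssim1/\alpha$. Consequently,
\begin{gather*}
\mathcal S_\theta=\iint a_\theta(x-x')\,\Omega_\theta(x)\,\partial_\theta\big[n_\theta(x)n_{\theta+d}(x')\big]\,dx\,dx'+\mathcal R_\theta,\\
|\mathcal R_\theta|\lesssim_K\Big(N^2+\frac{\|g_\theta u_\theta\|}\alpha\Big)\|u_{\theta+d}\|^2+\Big(N^2+\frac{\|g_{\theta+d}u_{\theta+d}\|}\alpha\Big)\|u_\theta\|^2.
\end{gather*}
Integrate over the circle with respect to $d\theta/\alpha$. After an integration by parts, the first term of $\mathcal S_\theta$ contributes $O(N)$, since $|\partial_\theta(a_\theta\Omega_\theta)|\lesssim N$. By Cauchy--Schwarz, \eqref{t3} and $\int_0^TN^2\lesssim1$, the integral of $|\mathcal R_\theta|$ in $\theta$ and $t$ is $O_K(\omega\log\mu)$. The boundary terms in time are $O(1)$. Hence
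\[
\alpha\int_0^T\!\!\int\!\!\iint w_r(x-x')n_\theta(x)n_{\theta+d}(x')\,dx\,dx'\,\frac{d\theta}\alpha\,dt\lesssim_K\omega\log\mu.
\]
Finally, \eqref{adapt} gives $n_\theta(x_0)\lesssim\mu^2\alpha\int(1+|x-x_0|/r)^{-2}n_\theta(x)\,dx$, and therefore
\[
n_\theta(x_0)\,n_{\theta+d}(x_0)\lesssim\mu^4\alpha^2r\iint w_r(x-x')n_\theta(x)n_{\theta+d}(x')\,dx\,dx'.
\]
Since $\mu^4\alpha^2r=\mu^3\alpha$, the proposition follows.
\end{proof}

\section{\texorpdfstring{$H^s$}{Hs} well-posedness}\label{well}
We first turn the bilinear estimate into a Strichartz estimate.

\begin{prop}\label{str}
Assume \eqref{H}. For every $\varepsilon>0$, every wave $u$ of frequency $\mu\ge2$ satisfies
\[
\|u\|_{L^4([0,T];L^\infty)}\lesssim_\varepsilon\mu^{s_*-2+\varepsilon}.
\]
\end{prop}
\begin{proof}
Note that $(\mu^3\omega)^{1/4}=\mu^{s_*-2}$. Let $K$ be a large constant. At a fixed time and for $\alpha_0\le\alpha\le1/K$, put
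\[
A(\alpha)=\sup_\theta\|u_\theta^\alpha\|_{L^\infty},\qquad B(\alpha)^4=\iint_{L\alpha\le|\theta-\theta'|\le4K\alpha}\big\||u^\alpha_\theta|\,|u^\alpha_{\theta'}|\big\|_{L^\infty}^2\frac{d\theta\,d\theta'}{\alpha^2},
\]
and define $A(1)$ in the same way. Given $\theta_0$, we have
\[
u_{\theta_0}^{K\alpha}=\Phi_{\theta_0}^{K\alpha}(D)\int_{|\theta-\theta_0|\le2K\alpha}u_\theta^\alpha\,\frac{d\theta}\alpha.
\]
Let $Z(x)=\int_{|\theta-\theta_0|\le2K\alpha}|u_\theta^\alpha(x)|\,d\theta/\alpha$. Write $Z^2$ as a double integral, and split it according to whether $|\theta-\theta'|<L\alpha$. This gives $Z^2\le2LA(\alpha)Z+C_KB(\alpha)^2$. Adapted multipliers are uniformly bounded on $L^\infty$, so
\[
A(K\alpha)\le C_2A(\alpha)+C_KB(\alpha),
\]
with $C_2\ge2$ independent of $K$. We iterate over $\alpha=K^{-1},K^{-2},\dots$, down to the last value that is at least $\alpha_0$. At that value, Bernstein's inequality gives $A\lesssim_K(\mu^2\alpha_0)^{1/2}=(\mu^3\omega)^{1/4}$. Proposition \ref{bilin} gives $\|B(\alpha)\|_{L^4_t}^4\lesssim_K\mu^3\omega\log\mu$ at each step. There are at most $\log\mu/\log K$ steps, so they cost a factor $C_2^{\log\mu/\log K}\le\mu^{\varepsilon/2}$ if $K$ is large. Since $\|u\|_{L^\infty}\lesssim A(1)$, the proof is complete.
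\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}(b)]
Let $s>s_*$. Under \eqref{H}, Lemma \ref{dec} and Proposition \ref{str} give
\[
\|\nabla P_\mu v\|_{L^4L^\infty}\lesssim\mu^{s_*-s+\varepsilon}+\mu^{5-s-s_*}.
\]
This is summable for small $\varepsilon$, and the term $\mu=1$ is trivial. Thus
\begin{equation}\label{apr}
\|\nabla v\|_{L^4([0,T];L^\infty)}\le C(s,M_1).
\end{equation}

The equations for $v$ form a symmetrizable hyperbolic system, with symmetrizer $\operatorname{diag}(W''(G),I)$. We use the classical theory of such systems, see \cite{HKM} and \cite[Chapter 4]{BCD}. It says that the solution with $H^\infty$ data continues as long as $|G|\le2\epsilon_0$ and $\int N\,dt<\infty$, and that on this interval
\begin{equation}\label{en}
\|v(t)\|_{H^l}\le C_l\|v(0)\|_{H^l}\exp\Big(C_l\int_0^tN\Big),\qquad l\ge0.
\end{equation}
Take $H^\infty$ data of norm at most $M_0$, with $|G(0)|\le\frac32\epsilon_0$. Consider an interval $[0,T']\subset[0,T]$ on which $|G|\le2\epsilon_0$ and $\|\nabla v\|_{L^2L^\infty}\le1$. By \eqref{en}, \eqref{H} holds there with $M_1=CM_0$. Then \eqref{apr} gives
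\[
\|\nabla v\|_{L^2L^\infty}\le T^{\frac14}C(s,M_1),\qquad|G|\le\tfrac32\epsilon_0+T^{\frac12}.
\]
For small $T=T(s,M_0)$, both bounds are strict improvements. By continuity, the solution exists on $[0,T]$ and satisfies \eqref{apr}.

We pass to rough data by the frequency envelope argument of \cite{IT2}. Let $U^n$ be the solution whose data are the given ones truncated at frequency $2^n$. For $n$ large in terms of $M_0$, the previous paragraph applies to it. The sequence
\[
b_n=\sum_{l\ge0}2^{-|n-l|/2}\,2^{l(s-1)}\|P_{2^l}v(0)\|_{L^2}
\]
belongs to $\ell^2$. Lemma \ref{rel} and \eqref{en} give
\[
\|v^{n+1}-v^n\|_{L^\infty L^2}\lesssim2^{-n(s-1)}b_n,\qquad\|v^n\|_{L^\infty H^s}\lesssim2^nb_n.
\]
Summing these bounds at each frequency, we find $\|v^{n'}-v^n\|_{L^\infty H^{s-1}}^2\lesssim\sum_{l\ge n}b_l^2$ for $n'>n$. The right side tends to zero uniformly on compact sets of data. Each $U^n$ depends continuously on the data, by Lemma \ref{rel} and interpolation. So $(U^n,\partial_tU^n)$ converges in $C([0,T];\Hs)$ to a solution, which satisfies \eqref{apr} and depends continuously on the data.

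Finally, let $U$ be any $H^s$ solution with the same data. As long as $|G|\le\epsilon_1$, Lemma \ref{rel} with $\tilde U=U^n$ shows that $U=\lim U^n$, and hence that $|G|\le2\epsilon_0<\epsilon_1$. Since $G$ is continuous in time with values in $L^\infty$, this holds on all of $[0,T]$.
\end{proof}

\end{document}
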